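\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\title{Noether--Lefschetz cycles and automorphic $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\val}{val}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
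\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\begin{abstract}
We study the cycles on $\cA_g$ along which an abelian variety has an abelian subvariety of dimension $h$. In cohomology, their Dirichlet series is a finite sum of standard $L$-functions of $\GL_{2h}$, and for $g>2h$ every symplectic cusp form of level one and the appropriate weights contributes. This extends to all $h$ the modularity theorem known for $h=1$. We also show that two $q$-series proposed by Greer and Tayou are not modular for $h\geq 2$, which disproves their conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cA_g$ be the moduli stack of complex principally polarized abelian varieties $(A,\theta)$ of dimension $g$, and fix an integer $h$ with $1\leq h\leq g/2$. For $\delta=(d_1\mid d_2\mid\cdots\mid d_h)$, let $\NL_\delta\in H^{2h(g-h)}(\cA_g)$ be the class pushed forward from the stack of pairs $B\subset A$, where $B$ is an abelian subvariety of dimension $h$ on which $\theta$ has type $\delta$. Cohomology will have complex coefficients. Let $Z(d)$ be the class pushed forward from the stack of homomorphisms $f:B\to A$ with finite kernel, $\dim B=h$, and $\int_B f^\ast\theta^h/h!=d$. Counting isogenies gives
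\begin{equation*}
Z(s):=\sum_{d\geq1}Z(d)\,d^{-s}=\zeta(s)\zeta(s-1)\cdots\zeta(s-2h+1)\sum_\delta \frac{\NL_\delta}{(d_1\cdots d_h)^{s}} .
\end{equation*}
Requiring $f^\ast\theta$ to be $d$ times a principal polarization gives a different class $Y(d)$. We write $Y^{\vir}(d)$ for the result of inserting the Hodge classes $\lambda_1\cdots\lambda_{h-1}$ of $B$ before pushing forward.

When $h=1$ the three families coincide. Greer--Lian \cite{GL} and Iribar L\'opez \cite{IL} conjectured that they are the coefficients of a modular form of weight $2g$, and this has now been proved in cohomology by Garc\'ia--Greer--Iribar L\'opez \cite{GGI} and by Yao \cite{Yao}.\footnote{A third proof, by Cheek, Tamura and Xia, is reported in \cite{GGI}.} For $h\geq2$, Greer and Tayou ask what modularity $\sum Y(d)q^d$ has, and conjecture that $\sum Y^{\vir}(d)q^d$ is a modular form of weight $2gh$ for $\SL_2(\bZ)$ \cite[\S3.1]{GT}. We will see that the automorphic forms governing these cycles live on $\GL_{2h}$.

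A \emph{symplectic cusp form} will mean a cuspidal automorphic representation $\pi$ of some $\PGL_{2n}$ over $\bQ$, unramified at every prime, whose exterior square $L$-function has a pole at $1$. Its \emph{weights} are the positive entries of its infinitesimal character. Put $w_l=g-2l+\frac32$. Let $\Psi$ be the finite set of isobaric representations of $\GL_{2h}$ of the form
\begin{equation}\label{eqn:Pi}
\Pi=\mathop{\boxplus}_{i=1}^{r}\ \mathop{\boxplus}_{j=1}^{e_i}\pi_i|\cdot|^{e_i+1-2j}\ \boxplus\mathop{\boxplus}_{l=k+1}^{h}\bigl(|\cdot|^{w_l}\boxplus|\cdot|^{-w_l}\bigr),\qquad 0\leq k\leq h .
\end{equation}
Here the $\pi_i$ are symplectic cusp forms, and the numbers $w+e_i+1-2j$, with $w$ a weight of $\pi_i$, are required to run exactly once through $w_1,\ldots,w_k$. For example, $\Psi$ contains every symplectic cusp form on $\PGL_{2h}$ of weights $w_1,\ldots,w_h$.

\begin{theorem}
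\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There are unique classes $v_\Pi\in H^{2h(g-h)}(\cA_g)$ such that
\begin{equation*}
Z(s)=\sum_{\Pi\in\Psi}L\bigl(s-g+\tfrac12,\Pi\bigr)\,v_\Pi .
\end{equation*}
The nonzero $v_\Pi$ form a basis for the span of the classes $\NL_\delta$.
\item Suppose that every $e_i$ in \eqref{eqn:Pi} equals $1$. If $g=2h$, suppose also that every $L(\frac12,\pi_i)$ is nonzero. Then $v_\Pi\neq0$.
\item If $h\geq2$, neither $\sum Y(d)q^d$ nor $\sum Y^{\vir}(d)q^d$ is a cohomology-valued modular form for $\SL_2(\bZ)$, for any weight and any constant term.
\end{enumerate}
\end{theorem}

The proof also expresses each individual class $\NL_\delta$, $Z(d)$ and $Y(d)$ in the basis of (i), with coefficients that are polynomials in the Satake parameters of $\Pi$; see \eqref{eqn:expansion}. For abelian surfaces, the cuspidal terms in (i) are spinor zeta functions of Siegel modular forms. Write $s_k=\dim S_k(\SL_2(\bZ))$ and $s_{j,k}$ for the dimension of the space of cusp forms of weight $\mathrm{Sym}^j\otimes\det^k$ for $\Sp_4(\bZ)$.

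\begin{corollary}
The series $Z(s)\prod_{l=0}^{h-1}(2\pi)^{-s}\Gamma(s-2l)$ continues meromorphically to $\bC$ and is multiplied by $(-1)^{gh}$ under $s\mapsto 2g-s$. If $h=2$ and $g\geq5$, the dimension $\nu_g$ of the span of the $\NL_\delta$ satisfies
\begin{equation*}
0\leq \nu_g-\bigl(1+s_{2g}+s_{2g}s_{2g-4}+s_{2g-6,4}\bigr)\leq s_{2g-2} .
\end{equation*}
In particular, $\nu_g\sim g^3/1080$.
\end{corollary}

We do not decide whether $v_\Pi$ vanishes for the parameters excluded from (ii), and we do not prove (i) in the Chow ring. Part (iii), being negative, holds there too.

Apart from the loci of real multiplication, the cycles $\NL_\delta$ are all of the components of the Noether--Lefschetz locus \cite{DL}. Their tautological projections were computed in \cite{IL}. For $h=1$, part (i) recovers the modularity theorem up to its constant term, and (ii) gives the dimension predicted in \cite[Conjecture~2]{GGI}. The proof in \cite{GGI} uses the Kudla--Millson series on $\cA_1\times\cA_g$. For larger $h$ that series has excess intersections \cite{GT}, and we work with Hecke operators instead. These are applied to the case $h=1$ in \cite{GGI}, and Ta\"ibi \cite{HT} used Arthur's classification to bound the pure cohomology of $\cA_g$.

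Our local computations follow the method of Hironaka and Sato \cite{HS}. The structure of the Hecke module in Proposition~\ref{prop:free} belongs to the general theory of Sakellaridis \cite{Sa}, and was described for $g=2h$ by Corato-Zanarella \cite{CZ}. Periods of residual Eisenstein series over a product of two symplectic groups were related to linear periods by Ginzburg, Rallis and Soudry \cite{GRS}; see also \cite{LO,FGO}. The proof of (ii) is a topological counterpart of that relation, carried out on the Borel--Serre boundary.

\section{Symplectic subspaces}\label{sec:local}

This section contains the local computations. Fix a prime $p$ and a self-dual symplectic $\bZ_p$-lattice $L$ with symplectic basis $a_1,\ldots,a_g,a_1^\ast,\ldots,a_g^\ast$. Put $V=L\otimes\bQ_p$, $K=\Sp(L)$ and $m=g-2h$. Let $\sH_p$ be the spherical Hecke algebra of $\Sp(V)$.

\subsection{The spherical transform}

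Let $X$ be the space of nondegenerate subspaces $U\subset V$ of dimension $2h$, with its invariant measure. The form on $U\cap L$ has elementary divisors $p^{\mu_1},\ldots,p^{\mu_h}$, each occurring twice, and we call the partition $\mu$ the \emph{type} of $U$. Every partition with at most $h$ parts occurs: take the span of the vectors $a_i$ and $p^{\mu_i}a_i^\ast+a_{h+i}$ for $i\leq h$. By Witt's theorem for direct summands of $L$, the types classify the $K$-orbits on $X$.

Let $\sM_p$ be the $\sH_p$-module of compactly supported $K$-invariant functions on $X$, and let $\varphi_0$ be the indicator function of type $0$. Let $R$ be the ring of Laurent polynomials in $\alpha_1,\ldots,\alpha_h$ invariant under permutations and inversions of the variables. The Satake isomorphism identifies $\sH_p$ with the class functions on $\SO_{2g+1}(\bC)$. Evaluation at the class with eigenvalues
\begin{equation}\label{eqn:shape}
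\alpha_l^{\pm1}p^{\pm1/2}\quad(1\leq l\leq h),\qquad p^{j}\quad(-m\leq j\leq m)
\end{equation}
defines a homomorphism $\vartheta:\sH_p\to R$.

For $1\leq i\leq h$, let $f_i(U)$ be the Pfaffian of the Gram matrix of the orthogonal projections of $a_1,\ldots,a_{2i}$ to $U$. Given real numbers $0<q_i\leq1$, set
\begin{equation}\label{eqn:alpha}
\omega(U)=\prod_{i=1}^h q_i^{\val f_i(U)},\qquad \alpha_l=p^{-w_l}q_l\cdots q_h .
\end{equation}
The function $\omega$ is bounded on compact sets and positive almost everywhere.

\begin{proposition}\label{prop:free}
The map $\vartheta$ is surjective, and there is an $\sH_p$-linear isomorphism $\Phi:\sM_p\to R$ with $\Phi(\varphi_0)=1$. With $\omega$ and $\alpha$ as in \eqref{eqn:alpha},
\begin{equation}\label{eqn:transform}
\int_X\varphi\,\omega=\Phi(\varphi)(\alpha)\int_X\varphi_0\,\omega .
\end{equation}
\end{proposition}

\begin{proof}
Consider the Borel subgroup stabilizing the flag defined by $a_1,\ldots,a_g$. An element with diagonal entries $t_j$ multiplies $f_i$ by $(t_1\cdots t_{2i})^{-1}$. Hence $\gamma\mapsto\int\varphi(\gamma^{-1}U)\omega(U)\,dU$ is a spherical vector in an unramified principal series. Since the square root of the modulus character is $\prod|t_j|^{g-j+1}$, its Satake parameter is \eqref{eqn:shape}. Thus
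\begin{equation}\label{eqn:eigen}
\int_X(T\varphi)\,\omega=\vartheta(T)(\alpha)\int_X\varphi\,\omega\qquad(T\in\sH_p).
\end{equation}

For $j\leq h$, let $T_j$ be the double coset of the torus element with $j$ entries $p$, $j$ entries $p^{-1}$, and the remaining entries $1$. Its Satake transform is a nonzero multiple of the $j$-th elementary symmetric function of the eigenvalues, plus a combination of the earlier ones. So $T_1,\ldots,T_h$ generate the same algebra as the first $h$ power sums. The map $\vartheta$ sends the $j$-th power sum to
\begin{equation*}
(p^{j/2}+p^{-j/2})\sum_l(\alpha_l^j+\alpha_l^{-j})+\text{constant},
\end{equation*}
and these elements generate $R$ freely. Therefore $\vartheta$ maps $\bC[T_1,\ldots,T_h]$ isomorphically onto $R$. The points $\alpha$ in \eqref{eqn:alpha} are Zariski dense, so \eqref{eqn:eigen} shows that $T\mapsto T\varphi_0$ is injective on $\bC[T_1,\ldots,T_h]$.

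If $L'$ is a $T_j$-neighbour of $L$, then $U\cap L\cap L'$ has index at most $p^j$ in $U\cap L$. Hence $T_j$ increases the size $|\mu|$ of the types in the support of a function by at most $j$. Give $T_j$ degree $j$. The polynomials of degree at most $n$ then inject into the functions supported on $|\mu|\leq n$. Both spaces have dimension equal to the number of partitions of size at most $n$ with at most $h$ parts, so the injection is a bijection. Define $\Phi(T\varphi_0)=\vartheta(T)$. Equation \eqref{eqn:eigen} gives \eqref{eqn:transform}, which in turn gives $\sH_p$-linearity.
\end{proof}

\subsection{Alternating matrices}

Let $\Alt=\bigwedge^2\bQ_p^{2h}$ be the space of alternating matrices, $\Alt_0$ the integral ones, and $\Alt_0^\times$ the unimodular ones. Write $\Pf_j(b)$ for the Pfaffian of the lower right $2j\times2j$ block of $b$. For $0<q_0,\ldots,q_{h-1}\leq1$, define
\begin{equation*}
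I(\phi)=\int_{\Alt}\phi(b)\prod_{i=0}^{h-1}q_i^{\val\Pf_{h-i}(b)}\,db,\qquad \xi_l=p^{1-2l}q_0\cdots q_{l-1}.
\end{equation*}
The orbits of $\GL_{2h}(\bZ_p)$ on $\Alt/\Alt_0$ are indexed by partitions with at most $h$ parts, which record the orders of the poles of the elementary divisors. Let $\sP_n$ be the space of invariant functions on $\Alt/\Alt_0$ supported on partitions of size at most $n$. The indicator $\phi_0$ of $\Alt_0$ spans $\sP_0$.

\begin{lemma}\label{lem:periodic}
For each $\phi\in\sP_n$ there is a symmetric polynomial $R_\phi$ of degree at most $n$ such that $I(\phi)=R_\phi(\xi_1^{-1},\ldots,\xi_h^{-1})\,I(\phi_0)$.
\end{lemma}

\begin{proof}
For $j\leq h$, let $C_j$ be the Hecke operator of $\GL_{2h}$ that sums over lattices $\Lambda\supset\bZ_p^{2h}$ with quotient $\bF_p^j$. Give it degree $j$. A monomial of degree $n$ in the $C_j$ carries $\phi_0$ to a sum of indicators of lattices $\bigwedge^2\Lambda$ with $[\Lambda:\bZ_p^{2h}]=p^n$. The Pfaffian of any principal submatrix of an element of $\bigwedge^2\Lambda$ lies in $p^{-n}\bZ_p$, so this sum belongs to $\sP_n$.

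The functional $I$ is semi-invariant under upper triangular matrices. If such a matrix has one diagonal entry $p^{-1}$, in position $2l-1$ or $2l$, and the others $1$, it multiplies $I$ by $p^{2h-1}(q_0\cdots q_{l-1})^{-1}$. It follows that $I(C_j\phi)$ is $I(\phi)$ times $p^{-j(j-1)/2}$ times the $j$-th elementary symmetric function of the $2h$ numbers $p^{2h-2}/\xi_l$ and $p^{2h-1}/\xi_l$. Passing to power sums, we see that these $h$ eigenvalues are algebraically independent symmetric polynomials in the $\xi_l^{-1}$, of degrees $1,\ldots,h$.

The polynomials of degree at most $n$ in the $C_j$ therefore inject into $\sP_n$. As in Proposition~\ref{prop:free}, the dimensions agree, so every $\phi\in\sP_n$ is obtained from $\phi_0$ in this way.
\end{proof}

The next formula is due to Hironaka and Sato \cite{HS}, who also determine the constant.

\begin{lemma}\label{lem:poles}
The product $I(\phi_0)\prod_l(1-\xi_l)$ is independent of $q_0$.
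\end{lemma}

\begin{proof}
The indicator $\phi$ of $p^{-1}\Alt_0^\times$ lies in $\sP_h$. Rescaling $b$ shows that $I(\phi)\prod\xi_l$ is positive and independent of $q_0$. By Lemma~\ref{lem:periodic}, it equals $I(\phi_0)R_\phi(\xi^{-1})\prod\xi_l$.

Now $\Pf_h(b)$ is $b_{12}\Pf_{h-1}(b)$ plus terms not involving $b_{12}$. Take $q_1\leq p^{-1}$ if $h\geq2$, and integrate first over $b_{12}$. We find that $I(\phi_0)$, a power series in $q_0$, converges for $q_0<p$. It tends to infinity as $q_0\to p$, because its part over the locus where $\Pf_{h-1}$ is a unit does. Hence $R_\phi$ vanishes along $\xi_1=1$. Being symmetric of degree at most $h$, it is a constant multiple of $\prod(1-\xi_l^{-1})$.
\end{proof}

\subsection{Counting sublattices}

Let $z_n\in\sM_p$ be the function counting the sublattices of finite index in $U\cap L$ whose Pfaffian has valuation $n$. For $x=(x_1,\ldots,x_{2h})\in V^{2h}$, let $\beta(x)$ be the Gram matrix. The measure $|\Pf\beta|^{-2g}dx$ is invariant under $\Sp(V)\times\GL_{2h}$. It is therefore the product of the invariant measure on $X$ with Haar measure on the bases of $U$, up to a constant.

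\begin{proposition}\label{prop:euler}
We have
\begin{equation*}
\sum_{n\geq0}\Phi(z_n)\,\bigl(p^{1/2-g}u\bigr)^n=\prod_{l=1}^h\frac1{(1-u\alpha_l)(1-u\alpha_l^{-1})} .
\end{equation*}
\end{proposition}

\begin{proof}
Let $y(x)$ be the matrix $(\langle x_i,a_j\rangle)_{i,j\leq2h}$. Put $P_0=\Pf\beta$ and $P_i=f_i\Pf\beta$, where $f_i$ is evaluated on the span of $x$. Up to sign, $P_i$ is the Pfaffian of $\beta$ bordered by the first $2i$ columns of $y$, so it is an integral polynomial in $x$. We compute the power series
\begin{equation*}
J=\int_{L^{2h}}\prod_{i=0}^hq_i^{\val P_i(x)}\,dx
\end{equation*}
in two ways. Set $t=q_0\cdots q_h$ and $u=p^{-g-1/2}t$, so that $\xi_l=u/\alpha_l$.

First, the decomposition of the measure and \eqref{eqn:transform} give
\begin{equation}\label{eqn:J1}
J=\kappa\sum_n\Phi(z_n)(\alpha)\,(p^{1/2-g}u)^n ,
\end{equation}
where $\kappa$ is the value of $J$ at $q_0=0$. It is a power series in $q_1,\ldots,q_h$. Its constant term is positive, since all of the $P_i$ can be units simultaneously.

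Second, put $b=y^{-1}\beta y^{-t}$. Jacobi's identity for complementary minors gives $P_i=\pm\det y\cdot\Pf_{h-i}(b)$, with $\Pf_0=1$. Push forward along $b$ the Haar measure on the part of $L^{2h}$ where $\val\det y=j$. The result is invariant under $\GL_{2h}(\bZ_p)$, which acts through a Levi subgroup of $K$. It is also invariant under translation by $\Alt_0$. Indeed, for an integral matrix $E$, the substitution $x_i\mapsto x_i+\sum_k(yE)_{ik}a_k$ preserves $L^{2h}$ and $y$, and adds $E^t-E$ to $b$. Finally, $b$ lies in $\bigwedge^2(y^{-1}\bZ_p^{2h})$. The measure therefore has a density $\phi_j\in\sP_j$, and
\begin{equation}\label{eqn:J2}
J=\sum_jt^jI(\phi_j)=I(\phi_0)\sum_jt^jR_{\phi_j}(\xi^{-1}) .
\end{equation}

Fix $q_1,\ldots,q_{h-1}$ and view these as series in $q_0$ and $q_h$. Each $\xi_l$ is proportional to $q_0$, each $\alpha_l$ to $q_h$, and $u$ to $q_0q_h$. By \eqref{eqn:J2} and Lemmas~\ref{lem:periodic} and~\ref{lem:poles}, the series
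\begin{equation*}
J\prod_l(1-u\alpha_l^{-1})(1-u\alpha_l)
\end{equation*}
contains only monomials $q_0^nq_h^j$ with $n\leq j$. By \eqref{eqn:J1}, it equals $\kappa\sum c_n(\alpha)u^n$ for some $c_n\in R$. As $\kappa$ does not vanish at $q_h=0$, no $c_n(\alpha)$ has a pole there. Varying $q_1,\ldots,q_{h-1}$, we conclude that $c_n$ has no monomial of negative total degree. Invariance under inversions then forces $c_n$ to be constant.

To find the constants, take $q_1=\cdots=q_h=1$. Then $J$ becomes Igusa's integral $J_{g,h}=\int t^{\val\Pf\beta}dx$ \cite{Ig}, which is computed as follows. Write $x_1=p^{i}x_1'$ with $x_1'$ primitive. The vector $(\langle x_1',x_j\rangle)_{j\geq2}$ is uniformly distributed in $\bZ_p^{2h-1}$, and a change of basis makes it $(p^{i'},0,\ldots,0)$. Then $\Pf\beta$ is $\pm p^{i+i'}$ times the Pfaffian of $x_3,\ldots,x_{2h}$, and these are independent and uniform in $x_1'^\perp/x_1'$. By induction,
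\begin{equation}\label{eqn:igusa}
J_{g,h}=\prod_{l=1}^h\frac{(1-p^{1-2l})(1-p^{2l-2-2g})}{(1-p^{1-2l}t)(1-p^{2l-2-2g}t)} .
\end{equation}
The denominator is $\prod(1-u\alpha_l^{-1})(1-u\alpha_l)$ at $\alpha_l=p^{-w_l}$. Thus $\sum c_nu^n=1$.
\end{proof}

Let $y_n\in\sM_p$ count the sublattices of $U\cap L$ whose Gram matrix lies in $p^n\Alt_0^\times$, and put $a(p^n)=\int_Xy_n\big/\int_X\varphi_0>0$.

\begin{lemma}\label{lem:ap}
The number $a(p)$ is the value at $p$ of a polynomial depending only on $g$ and $h$. This polynomial takes the value $2^h$ at $1$.
\end{lemma}

\begin{proof}
The number $a(p)$ is $p^{2gh}$ times the ratio of the probabilities that $\beta(x)\in p\Alt_0^\times$ and that $\beta(x)\in\Alt_0^\times$, for uniformly distributed $x\in L^{2h}$. By \eqref{eqn:igusa}, the second probability is $c\prod_{i=0}^{h-1}(1-p^{2i-2g})$, where $c=\prod_l(1-p^{1-2l})$ is the proportion of alternating forms on $\bF_p^{2h}$ that are nondegenerate.

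For the first, view $x$ modulo $p$ as a map $\bF_p^{2h}\to L/pL$. The probability that it has isotropic image and a prescribed kernel $N$ of dimension $j$ is
\begin{equation*}
p^{-2gj-\binom{2h-j}2}\prod_{i=0}^{2h-j-1}(1-p^{2i-2g}).
\end{equation*}
Given this, $\beta/p$ is uniformly distributed modulo $p$ among the forms vanishing on $N\times N$. Summed over $N$, the probability that such a form is nondegenerate is $c\,p^{\binom j2}G_j(p)$. Here $G_j(p)=\binom hj_p\prod_{i=h-j+1}^h(1+p^i)$ is the number of isotropic $j$-planes in a symplectic space $\bF_p^{2h}$. Collecting the factors gives
\begin{equation*}
a(p)=\sum_{j=0}^hG_j(p)\prod_{i=1}^{h-j}\bigl(p^{2g-2h+1}-p^{2i-1}\bigr).
\end{equation*}
At $p=1$ only the term $j=h$ survives.
\end{proof}

\section{Hecke operators}

We now transfer these computations to $\cA_g$. From here on $L$ is a self-dual symplectic lattice over $\bZ$, $V=L\otimes\bQ$, and $\Gamma=\Sp(L)$. Thus $\cA_g=\Gamma\backslash D$, where $D$ is the Siegel space.

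\subsection{Translates of the product locus}\label{sec:translates}

A nondegenerate subspace $U\subset V$ of dimension $2h$ determines the involution $\iota_U$ that is $1$ on $U$ and $-1$ on $U^\perp$. Its fixed locus $D_U\subset D$ consists of the complex structures for which $U$ defines an abelian subvariety. A function $\varphi\in\bigotimes'_p\sM_p$ depends on $U$ only through its type $\delta$, and defines the $\Gamma$-invariant cycle $\sum_U\varphi(U)D_U$. Let $[\varphi]$ be its class on $\cA_g$. The class $\NL_\delta$ comes from the indicator of type $\delta$, the class $Z(\prod p^{n_p})$ from $\bigotimes z_{n_p}$, and $Y(\prod p^{n_p})$ from $\bigotimes y_{n_p}$. In particular, $[\varphi_0]$ is the class of $\cA_h\times\cA_{g-h}$.

A Hecke correspondence on $\cA_g$ changes the lattice $L$ and leaves $U$ and the complex structure alone. Hence $\varphi\mapsto[\varphi]$ is linear over $\sH=\bigotimes_p\sH_p$. So is the map $\varphi\mapsto[\varphi]^{\vir}$ obtained by inserting $\lambda_1\cdots\lambda_{h-1}$ of the subvariety, because an isogeny induces an isomorphism of Hodge bundles. Write $\deg$ for the character of $\sH$ that counts cosets. It corresponds to the point $\alpha_l=p^{-w_l}$.

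\begin{lemma}\label{lem:volume}
There is a linear form $\epsilon$ on $H^\ast(\cA_g)$ with $\epsilon[\varphi_0]\neq0$ and $\epsilon[T\varphi]=\deg(T)\,\epsilon[\varphi]$ for all $T$ and $\varphi$. The same is true with $[\,\cdot\,]^{\vir}$ in place of $[\,\cdot\,]$.
\end{lemma}

\begin{proof}
Pass to a level cover with a smooth projective toroidal compactification whose boundary has simple normal crossings. For an algebraic class $z$, choose an algebraic extension $\bar z$ and put $\epsilon(z)=\int\bar z\,\lambda_g\lambda_1^N$, with $N$ chosen to reach the top degree. Two extensions differ by Gysin images from the boundary divisors, on which $\lambda_g$ vanishes \cite{CMOP}. So $\epsilon$ is well defined on algebraic classes, and we extend it arbitrarily.

By Mumford's theorem \cite{Mu}, $\epsilon[\varphi]$ and $\epsilon[\varphi]^{\vir}$ are the integrals of the corresponding Chern forms over the open cycles. These forms are compatible with translation by $\Sp(V)$, so $T$ multiplies the integrals by $\deg T$.

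For $\varphi_0$, proportionality replaces the integral by one over a product of two Lagrangian Grassmannians. There $\lambda_1$ is ample up to sign, and $\lambda_g$ is the product of the top Chern classes of the factors. On the first factor, $\lambda_h$ and $\lambda_1\cdots\lambda_h$ are Schubert classes up to sign, as is $\lambda_{g-h}$ on the second. The integral is therefore nonzero in both cases.
\end{proof}

\subsection{Arthur parameters}

Algebraic classes on $\cA_g$ lift to the intersection cohomology of the Satake compactification. This is $L^2$-cohomology, by Zucker's conjecture as proved by Looijenga and Saper--Stern, and it is computed by the discrete spectrum \cite{BC}. We use the following consequence of Arthur's classification. We write $c_p$ for the multiset of Satake eigenvalues at $p$.

\begin{theorem}[{\cite{Ar}; see the appendix of \cite{HT}}]
The algebraic classes lie in a semisimple $\sH$-submodule of $H^\ast(\cA_g)$. Each of its characters is given by a formal sum $\psi=\boxplus\,\pi_i[d_i]$ with the following properties. The $\pi_i$ are self-dual cuspidal representations of groups $\PGL_{N_i}$, unramified at every prime, symplectic for even $d_i$ and orthogonal for odd $d_i$. The multiset $c_p(\psi)$ is the union of the $p^jc_p(\pi_i)$ for $j=\frac{d_i-1}2,\frac{d_i-3}2,\ldots,\frac{1-d_i}2$. The infinitesimal characters of the $\pi_i$, shifted by the same numbers $j$, run exactly once through $-g,\ldots,g$.
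\end{theorem}

The $\pi_i$ are regular, so the elements of $c_p(\pi_i)$ have absolute value $1$ (\cite{Cl}; see \cite[\S8.2]{CL}).

\begin{lemma}\label{lem:parameters}
Suppose that $c_p(\psi)$ has the form \eqref{eqn:shape} for every $p$. Then there is $\Pi\in\Psi$ such that $c_p(\Pi)=\{\alpha_l^{\pm1}\}$ for every $p$.
\end{lemma}

\begin{proof}
For $z$ on the unit circle, form the alternating sum over $j\in\bZ$ of the multiplicities of $zp^j$ in $c_p(\psi)$. A pair $\{\alpha p^{1/2},\alpha p^{-1/2}\}$ contributes nothing, and neither does a summand with $d_i$ even. We obtain an equality of virtual multisets
\begin{equation*}
\sum_{d_i\text{ odd}}(-1)^{(d_i-1)/2}c_p(\pi_i)=(-1)^m\{1\}.
\end{equation*}
The $\pi_i$ with $d_i$ odd are distinct, since their infinitesimal characters are disjoint. By the theorem of Jacquet and Shalika on isobaric sums \cite{JS}, there is exactly one of them. It is trivial, and its $d_i$ is $2g'+1$ with $g'\equiv m\pmod 2$. As $p^m$ occurs in $c_p(\psi)$, we have $g'\geq m$. Hence $g'=g-2k$ with $0\leq k\leq h$.

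Write $d_i=2e_i$ for the other summands. Their shifted weights partition $\{g'+1,\ldots,g\}$ into intervals of even length. Splitting these into consecutive pairs gives pairs centred at $w_1,\ldots,w_k$, so \eqref{eqn:Pi} defines an element $\Pi\in\Psi$. By construction,
\begin{equation*}
c_p(\psi)=p^{1/2}c_p(\Pi)\cup p^{-1/2}c_p(\Pi)\cup\{p^{-m},\ldots,p^m\}.
\end{equation*}
The element $[p^{1/2}]+[p^{-1/2}]$ is not a zero divisor in the group ring of $\bC^\times$, so comparison with \eqref{eqn:shape} finishes the proof.
\end{proof}

For $\Pi\in\Psi$, let $\chi_\Pi$ be the character of $\sH$ obtained by composing each $\vartheta$ with evaluation at $c_p(\Pi)$. The cancellation just used and \cite{JS} show that these characters are distinct.

\section{The boundary}

In this section we pair the product locus with compactly supported classes on a face of the Borel--Serre compactification. The pairing will turn out to be a product of $L$-values.

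\begin{proposition}\label{prop:boundary}
If $\Pi$ satisfies the hypotheses of part (ii) of the main theorem, then $[\varphi_0]$ has a nonzero component in the generalized eigenspace of $\chi_\Pi$.
\end{proposition}

The case $k=0$ follows from Lemma~\ref{lem:volume}, so assume $k>0$. Let $\pi_i$ be a representation of $\PGL_{2n_i}$ with weights $\{w_l:l\in S_i\}$. The sets $S_i$ partition $\{1,\ldots,k\}$. Put $g'=g-2k$.

\subsection{A Lie algebra computation}

Choose a decomposition
\begin{equation*}
V=W_1\oplus\cdots\oplus W_r\oplus V_0\oplus W_r^\ast\oplus\cdots\oplus W_1^\ast
\end{equation*}
compatible with $L$, where $W=\bigoplus W_i$ is isotropic with dual $W^\ast$, and $\dim W_i=2n_i$. Let $P=MN$ be the stabilizer of the flag $W_1\subset W_1\oplus W_2\subset\cdots\subset W$, with $M=\prod\GL(W_i)\times\Sp(V_0)$. Choose $U_0$ of type $(1,\ldots,1)$ such that $\iota=\iota_{U_0}$ lies in $M$ and has signature $(n_i,n_i)$ on each $W_i$. Then $U_0\cap V_0$ has dimension $2(h-k)$. Let $\fn$ be the complexified Lie algebra of $N$, and put $b=\dim\fn^\iota$.

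\begin{lemma}\label{lem:kostant}
The space $\bigwedge^b\fn^\ast$ contains an irreducible $M$-module $F=F_1\boxtimes\cdots\boxtimes F_r\boxtimes\bC$ of closed forms whose restriction to $\bigwedge^b\fn^\iota$ is nonzero. Its infinitesimal character is $\nu-\rho_P$, where $\nu$ has entries $\pm w_l-\frac12$, $l\in S_i$, on $W_i$, and entries $g',\ldots,1$ on $V_0$.
\end{lemma}

\begin{proof}
We choose a basis $v_{\pm1},\ldots,v_{\pm g}$ of $V_\bC$ with $\langle v_j,v_{-j}\rangle=1$ for $j>0$, and all other pairings between basis vectors of non-opposite index zero. The vectors with $|j|\leq g'$ span $V_0$. For $l\in S_i$ and $j=w_l+\frac12$, we take $v_{j-1},v_{-j}\in W_i$ with $\iota v_{j-1}=-v_{-j}$. The dual vectors $v_{1-j},v_j\in W_i^\ast$ then satisfy $\iota v_j=v_{1-j}$.

Let $\nu$ be the diagonal element acting on $v_j$ by $j$. It is Weyl conjugate to $\rho$, and has the stated entries. Let $\fn'\subset\fn$ be the sum of the root spaces on which $\nu$ is negative. By Kostant's theorem \cite{Ko}, the wedge product of the linear forms dual to these root spaces generates an irreducible $M$-module $F$ of closed forms, with extreme weight $\nu-\rho$ and infinitesimal character $\nu-\rho_P$. The group $\Sp(V_0)$ acts trivially on $F$. It suffices to prove that the projection $\fn^\iota\to\fn'$ along the other root spaces is an isomorphism.

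Let $\tau$ be the diagonal element that is zero on $V_0$ and, for $j=w_l+\frac12$ and $l\leq k$, acts by $\pm w_l$ on $v_{\pm j}$ and $v_{\pm(j-1)}$. Decompose $\fn=\fn_{<0}\oplus\fn_0\oplus\fn_{>0}$ by the sign of $\tau$. Since $\iota\tau\iota=-\tau$, the involution exchanges $\fn_{<0}$ and $\fn_{>0}$. The space $\fn_0$ is spanned by the $k$ root vectors
\begin{equation*}
v_j\mapsto v_{j-1},\qquad v_{1-j}\mapsto-v_{-j}\qquad(j=w_l+\tfrac12),
\end{equation*}
because the opposite root vectors do not preserve $W$. These are fixed by $\iota$, and $\nu$ is negative on them. Thus $\fn^\iota$ projects isomorphically to $\fn_{<0}\oplus\fn_0$. The eigenvalue of $\tau$ on $v_j$ is a nondecreasing function of $j$, so $\fn_{<0}\oplus\fn_0=\fn'$.
\end{proof}

The restriction map in the lemma is equivariant for the centralizer $M^\iota$. It factors as a product of nonzero linear forms $\ell_i$ on the $F_i$, since $\GL_{n}\times\GL_{n}$ is a spherical subgroup of $\GL_{2n}$. Now $\fn^\iota$ is the sum of the nilradicals of parabolic subalgebras of $\mathfrak{sp}_{2h}$ and $\mathfrak{sp}_{2g-2h}$ with the same block sizes $n_i$. The groups $\GL(W_i\cap U_0)$ and $\GL(W_i\cap U_0^\perp)$ therefore act on $\det\fn^\iota$ by powers of the determinant whose exponents differ by $2(g-h)-2h=2m$. So $S(\GL_{n_i}\times\GL_{n_i})$ acts on $\ell_i$ by the power $\pm2m$ of the determinant of the first factor.

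\subsection{Modular symbols}

Write $X_n=\SL_n(\bR)/\SO(n)$. The fixed locus in $X_{2n}$ of an involution of signature $(j,2n-j)$ has dimension
\begin{equation}\label{eqn:dimension}
n^2+n-1+(n-j)^2 .
\end{equation}
We need the cohomological form of the Friedberg--Jacquet integral, due to Ash--Ginzburg \cite{AG} and Grobner--Raghuram \cite{GR}, together with Sun's nonvanishing theorem for its archimedean factor. At level one, the integral has no other local correction factors.

\begin{theorem}[{\cite{FJ,GR,Su}; see also \cite[Theorem~3.11]{JST}}]
Let $\pi$ be a symplectic cusp form on $\PGL_{2n}$, and let $F$ be an irreducible representation of $\SL_{2n}$ with the same infinitesimal character. Let $\ell$ be a nonzero linear form on $F$ on which $S(\GL_n\times\GL_n)$ acts by the power $\pm2j$ of the first determinant. Then there is a class
\begin{equation*}
\eta\in H_c^{n^2+n-1}(\SL_{2n}(\bZ)\backslash X_{2n},F)
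\end{equation*}
in the Hecke eigenspace of $\pi$ such that the integral of $\ell(\eta)$ over $\SL_n(\bZ)^2\backslash X_{2n}^\iota$, for $\iota=\mathrm{diag}(1_n,-1_n)$, is a nonzero multiple of $L(\frac12+j,\pi)$.
\end{theorem}

Apply this to $\pi_i$, $F_i$ and $\ell_i$, with $j=m$, to obtain compactly supported closed forms $\eta_i$. Their periods are nonzero. For $m=0$ this is our hypothesis, and for $m\geq1$ the Euler product for $L(\frac12+m,\pi_i)$ converges absolutely.

By Lemma~\ref{lem:volume}, the class of $\cA_{h-k}\times\cA_{g-h-k}$ in $\cA_{g'}$ has a nonzero component in the generalized eigenspace of $\deg$. This is also true when $h=k$, as the class is then $1$. Poincar\'e duality gives a compactly supported closed form $\eta_0$ on $\cA_{g'}$, with class in that generalized eigenspace, whose integral over this product is nonzero.

\subsection{The pairing}

\begin{proof}[Proof of Proposition~\ref{prop:boundary}]
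Let $\Gamma_P^+$ be the subgroup of $\Gamma\cap P$ with determinant $1$ on each block $W_i$. In horospherical coordinates,
\begin{equation*}
D=N(\bR)\times X_M\times A_P,\qquad X_M=X_{2n_1}\times\cdots\times X_{2n_r}\times D_0,
\end{equation*}
where $D_0$ is the Siegel space of $V_0$ and $A_P\simeq\bR_{>0}^r$. The orbifold $\partial_P=\Gamma_P^+\backslash(N(\bR)\times X_M)$ is oriented, and $\partial_P\times A_P\to\cA_g$ is a covering. View the elements of $F$ as left invariant forms on $N(\bR)$. Then $\eta=\eta_1\wedge\cdots\wedge\eta_r\wedge\eta_0$ is a compactly supported closed form on $\partial_P$. Pulling back and integrating against $\eta$ defines a linear form $\langle\,\cdot\,,\eta\rangle$ on $H^\ast(\cA_g)$.

We first determine its Hecke eigenvalues. By the Iwasawa decomposition, each Hecke operator has coset representatives in $P(\bQ)$ with positive determinant on every block. It therefore lifts to a correspondence on $\partial_P\times A_P$ commuting with $A_P$. On forms with values in $F$, it acts through its constant term along $P$. This is the usual description of boundary cohomology as an algebraically induced module \cite[Chapter~4]{HR}. The shift $\rho_P$ in Lemma~\ref{lem:kostant} converts algebraic induction to normalized induction, and $\nu$ has average $-\frac12$ on each $W_i$. Hence $\eta$ lies in the generalized eigenspace of the representation induced from
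\begin{equation*}
\pi_1|\det|^{1/2}\otimes\cdots\otimes\pi_r|\det|^{1/2}\otimes\mathbf 1_{\Sp(V_0)} .
\end{equation*}
The corresponding character is $\chi_\Pi$. The Hecke operators of $\Sp(V)$ are self-adjoint for Poincar\'e duality, so $\langle\,\cdot\,,\eta\rangle$ vanishes on all other generalized eigenspaces. It remains to show that $\langle[\varphi_0],\eta\rangle\neq0$.

We compute on a slice $\partial_P\times\{a\}$ with $a$ far into the positive chamber. The subspaces $U$ of type $(1,\ldots,1)$ are those along which $L$ splits, so $\iota_U\in\Gamma$. By reduction theory \cite{BS}, for $a$ sufficiently large, an element of $\Gamma$ with a fixed point above the support of $\eta$ must lie in $P$. Only those $U$ with $\iota_U\in P$ can therefore contribute.

Such an involution is conjugate under $N(\bR)$ to an element of $M$, and $\eta$ is invariant under $N(\bR)$. After conjugating, we have
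\begin{equation*}
D_U=N(\bR)^{\iota_U}\times X_M^{\iota_U}\times A_P ,
\end{equation*}
which is transverse to the slice. The form $\eta$ has degree $n_i^2+n_i-1$ along $X_{2n_i}$. By \eqref{eqn:dimension}, its restriction to the slice of $D_U$ vanishes unless $\iota_U$ has signature $(n_i,n_i)$ on each graded piece of the flag.

The remaining subspaces form a single orbit under $\Gamma\cap P$. Indeed, $\Gamma$ is transitive on splittings of $L$ of given ranks, and the symplectic group of each summand is transitive on its rational isotropic flags of given dimensions. They also form a single orbit under $\Gamma_P^+$, since the stabilizer of $U_0$ contains elements with arbitrary signs of determinants on the blocks. So there is only one term, that of $U_0$.

Pass to a finite cover of this component and integrate first over the compact quotient of $N(\bR)^\iota$. This applies $\ell_1\otimes\cdots\otimes\ell_r$ to the coefficients of $\eta$, up to a nonzero constant. Thus $\langle[\varphi_0],\eta\rangle$ is a nonzero multiple of
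\begin{equation*}
\prod_{i=1}^r\int_{\SL_{n_i}(\bZ)^2\backslash X_{2n_i}^\iota}\ell_i(\eta_i)\ \cdot\int_{\cA_{h-k}\times\cA_{g-h-k}}\eta_0 ,
\end{equation*}
and every factor is nonzero.
\end{proof}

\section{Proof of the main theorem}

Parts (i) and (ii) come from decomposing the product locus into Hecke eigenclasses. Part (iii) needs only the volumes of the cycles.

\subsection{The eigenclasses}

Write $[\varphi_0]$ as a sum of eigenvectors with distinct characters. By Proposition~\ref{prop:free}, the kernel of $\vartheta$ annihilates $\varphi_0$ at every prime, so it annihilates each summand. The Satake parameters of each summand therefore have the form \eqref{eqn:shape}. By Lemma~\ref{lem:parameters}, we have $[\varphi_0]=\sum_{\Pi\in\Psi}v_\Pi$, where $\sH$ acts on $v_\Pi$ through $\chi_\Pi$.

Since $\varphi_0$ generates $\bigotimes'\sM_p$, the span of the $\NL_\delta$ is the Hecke module generated by $[\varphi_0]$. The characters $\chi_\Pi$ are distinct, so the nonzero $v_\Pi$ are a basis for it. More precisely,
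\begin{equation}\label{eqn:expansion}
\Bigl[\bigotimes\nolimits_p\varphi_p\Bigr]=\sum_{\Pi\in\Psi}\ \prod_p\Phi(\varphi_p)\bigl(c_p(\Pi)\bigr)\;v_\Pi .
\end{equation}
Apply this to the functions $\bigotimes z_{n_p}$, and take $u=p^{g-1/2-s}$ in Proposition~\ref{prop:euler}. This gives the formula in (i). The $v_\Pi$ are unique because distinct normalized Euler products are linearly independent. Part (ii) is Proposition~\ref{prop:boundary}.

\subsection{Principal polarizations}

Suppose that one of the series in (iii) is a modular form of weight $k$. Apply the linear form of Lemma~\ref{lem:volume} and divide by the first coefficient. By \eqref{eqn:transform} with $\omega=1$, the result is a scalar modular form
\begin{equation*}
f=a(0)+\sum_{d\geq1}a(d)q^d,\qquad a\Bigl(\prod p^{n_p}\Bigr)=\prod a(p^{n_p}),
\end{equation*}
with $a(p^n)$ as in Lemma~\ref{lem:ap}. It is nonconstant, so $k>0$.

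Let $T(p)$ be the classical Hecke operator. By multiplicativity, $T(p)f-a(p)f$ is a power series in $q^p$. A modular form of level one and positive weight with this property is zero. Hence $f$ is a normalized eigenform. It is not a cusp form: its coefficients are positive, whereas a cusp form tends to zero as $\tau\to0$ along the imaginary axis. So $f$ is an Eisenstein series, and $a(p)=1+p^{k-1}$ for every prime $p$. This is then an identity of polynomials. Evaluating at $1$ and using Lemma~\ref{lem:ap} gives $2^h=2$, which proves (iii).

\subsection{Proof of the corollary}

A symplectic cusp form has gamma factor $\prod_w(2\pi)^{-s}\Gamma(s+w)$, up to a constant, and root number $\prod_w i^{2w+1}$, where $w$ runs over its weights. The pair $|\cdot|^{w}\boxplus|\cdot|^{-w}$ obeys the same rule, being attached to the Eisenstein series of weight $2w+1$. The shifts $e_i+1-2j$ in \eqref{eqn:Pi} are symmetric about zero. Thus every $L(s-g+\frac12,\Pi)$ has the gamma factor in the statement and root number $\prod_l i^{2w_l+1}=(-1)^{gh}$. This proves the functional equation.

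Now let $h=2$. There is one parameter with $k=0$, and there are $s_{2g}$ with $k=1$. For $k=2$ there are $s_{2g}s_{2g-4}$ sums of two forms on $\PGL_2$, and $s_{2g-2}$ parameters with $e_1=2$. The remaining parameters are the symplectic cusp forms on $\PGL_4$ of weights $g-\frac12$ and $g-\frac52$. There are $s_{2g-6,4}$ of these \cite[\S9.1]{CL}. Part (ii) applies to every parameter except those with $e_1=2$, and this gives the bounds on $\nu_g$.

Finally, Tsushima's dimension formula \cite{Ts}, which is valid in weight $\det^4$ by \cite{Pe}, gives $s_{j,4}\sim j^3/8640$ for even $j$. The other terms are $O(g^2)$, so $\nu_g\sim g^3/1080$. \qed

\end{document}
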